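\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ac}{\mathrm{ac}}
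\newcommand{\sg}{\mathrm{s}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\title[Quantum ergodicity from absolutely continuous spectrum]{Quantum ergodicity for large quantum graphs from absolutely continuous spectrum alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let finite quantum graphs with bounded data and $\delta$-couplings converge, in the sense of Benjamini--Schramm, to a random quantum tree. Suppose they cannot be split into two macroscopic parts by removing a negligible set of edges. We prove quantum ergodicity and quantum weak mixing at all energies where the tree has purely absolutely continuous spectrum. This establishes a principle conjectured by Ingremeau, Sabri and Winn, so far known only under uniform moment bounds on the Green's function. The proof also applies to discrete Schr\"odinger operators, where it removes the corresponding hypothesis from the theorem of Anantharaman and Sabri. For an arbitrary limiting tree, we bound the quantum variance by the mass of the singular spectrum.
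\end{abstract}

\maketitle

\section{Introduction}

The quantum ergodicity theorem \cite{Shni,Zel,CdV} says that on a compact manifold with ergodic geodesic flow, most Laplace eigenfunctions spread uniformly as the eigenvalue grows. On a fixed quantum graph with generic lengths, the analogous statement fails except in trivial cases \cite{CdV15}. A fruitful substitute is to keep the energy bounded and let the graph grow. We first recall what is known in this regime.

The first result is due to Anantharaman and Le Masson \cite{ALM}, for the adjacency matrices of regular expanders with few short cycles; see also \cite{A}. Anantharaman and Sabri \cite{AS} extended it to discrete Schr\"odinger operators on expanders converging to a random tree. Their hypothesis \textbf{(Green)} requires bounds, uniform up to the real axis, on inverse moments of the imaginary parts of the Green's functions of the half-trees. It implies that the spectrum of the tree is purely absolutely continuous (AC), but it is stronger. For instance, it fails at the band edges of the regular tree.

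For quantum graphs, Ingremeau, Sabri and Winn \cite{ISW} treated regular equilateral expanders, on compact subintervals of a band. In their introduction they conjectured a general principle: \emph{if expanding quantum graphs converge to a quantum tree, random or not, whose spectrum in an interval is purely AC, then quantum ergodicity holds in that interval.} The closest result is the subsequent theorem of Anantharaman, Ingremeau, Sabri and Winn \cite{AISW}. It covers non-equilateral graphs with bounded data and $\delta$-couplings, under a version of \textbf{(Green)}. It also requires degrees at least $3$, symmetric Lipschitz potentials, a two-sided spectral gap, real eigenfunctions, and an interval avoiding the Dirichlet eigenvalues of every edge.

More recently, Bordenave, Letrouit and Sabri \cite{BLS} used trace computations to prove quantum mixing, locally in energy, on Schreier graphs whose limit is a Cayley graph and need not be a tree. To treat all observables they assume strong convergence, the rapid decay property and uniform resolvent estimates. Neither their results nor ours contain the other.

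In this paper we prove the conjectured principle for graphs with bounded data and $\delta$-couplings. Neither \textbf{(Green)} nor any of the five further restrictions of \cite{AISW} is needed. The spectral gap is replaced by the absence of sparse macroscopic cuts, and the conclusion is strengthened to weak mixing in the sense of Zelditch \cite{ZelMix}. For this stronger conclusion we show that eigenvalues of the limit must be excluded, and so must sparse cuts when the limit is ergodic. All of this holds for discrete operators as well, even with unbounded degrees.

We do not estimate the quantum variance on the finite graphs. Instead we pass to the limit together with the observable, and prove that an equivariant operator commuting with the Schr\"odinger operator $H$ of the tree is a function of $H$ on the AC subspace. The operator-algebraic view of quantum ergodicity goes back to Zelditch \cite{ZelC}. For periodic operators on homogeneous trees, our statement corresponds to classical facts: the radial algebra of a free group is maximal abelian \cite{Py}, and the boundary representations are irreducible \cite{FTS} (see also \cite{KSS}). We use the non-backtracking eigenfunctions of \cite{A,AS,ISW}, and their orthogonality, which underlies the Poisson expansion of \cite{ASP}. The new ingredient is a pair of mass transport arguments at a fixed real energy. They involve only quantities bounded by $1$, and this is why no moment hypothesis appears.

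Section~\ref{sec:results} states the results. Section~\ref{sec:relations} describes the generalized eigenspaces of a quantum tree in discrete terms. The main theorem is proved in Section~\ref{sec:proof}, and its converse and corollaries in Section~\ref{sec:converse}. A continuity lemma is left to the appendix.

\section{Presentation of the results}\label{sec:results}

\subsection{Background on quantum graphs}
Our graphs $G$ are connected and locally finite, without loops or multiple edges, and have vertex set $V$. A directed edge $b$ has origin $o_b$, terminus $t_b$ and reversal $\hat b$. Its set of successors is $\cN_b^+=\{e: o_e=t_b,\ e\ne\hat b\}$. We treat two models in parallel, and write $\bG$ for a graph together with its data.

\smallskip
\textbf{(Q)} \emph{Quantum graphs.} Fix $D\geq1$. Degrees are at most $D$, and edges are intervals with lengths in $[1/D,D]$. We are given a real measurable potential $U$ on the edges and real couplings $\alpha_x$, with $|U|\le D$ and $|\alpha_x|\le D$. The operator $H\psi=-\psi''+U\psi$ acts on the functions in $\bigoplus W^{2,2}$ which are continuous at the vertices and satisfy
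\[
\sum_{b:\,o_b=x}\psi_b'(0)=\alpha_x\psi(x)\qquad (x\in V).
\]
It is self-adjoint on $L^2(\bG)$, and bounded below in terms of $D$ \cite{BK}. The \emph{cell} of $x$ is the union of the half-edges at $x$, and $\one_x$ is multiplication by its indicator.

\smallskip
\textbf{(C)} \emph{Combinatorial graphs.} Here $L^2(\bG)=\ell^2(V)$ and $H$ is the adjacency operator plus a potential $U:V\to\R$. We let $\one_x$ be the projection onto $\delta_x$, and integrals over $\bG$ are sums. Neither $U$ nor the degrees need be bounded.

\smallskip
In both models $\sum_x\one_x=1$. The \emph{observables of range $r$} form the set
\[
\mathscr K_r(\bG)=\{K:\ \|K\|\le1,\ \ \one_xK\one_y=0\text{ if }d(x,y)>r\}.
\]
Multiplication operators have range $0$. Up to normalization, the integral operators of \cite{ISW,AISW} belong to some $\mathscr K_r$.

\subsection{Spectral theory on the limiting tree}
A sequence of rooted graphs converges if, for every $R$, the balls of radius $R$ are eventually isomorphic to that of the limit, by isomorphisms under which the data converge. For edge potentials, rescaled to $[0,1]$, we only ask for weak-$*$ convergence. Let $\bG_N$ be finite graphs with $N$ vertices, where $N\to\infty$ along a sequence of integers. We consider two assumptions.

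\medskip
\textbf{(BST)} Rooted at a uniform vertex, $\bG_N$ converges in law to a random rooted tree $(\bT,o)$, with law $\Pb$. In model \textbf{(C)} we also require that the degrees be uniformly integrable, and that $H_\bT$ be almost surely (a.s.) essentially self-adjoint on finitely supported functions. Both requirements are automatic for bounded degrees.

\medskip
\textbf{(WEXP)} For every $\eps>0$ there is $\delta>0$ such that, for large $N$, every $X\subset V_N$ with $\eps N\le|X|\le(1-\eps)N$ is joined to its complement by at least $\delta N$ edges.

\medskip
In model \textbf{(Q)}, any sequence with few short cycles satisfies \textbf{(BST)} along a subsequence, by compactness. Expanders satisfy \textbf{(WEXP)}, which is the asymptotic expansion of \cite{LNSZ}. It allows bipartite graphs, leaves and long chains of vertices of degree $2$.

Let $E_B$, for Borel $B\subset\R$, be the spectral projections of $H_\bT$. Let $P_\ac$ and $P_\sg$ be the projections onto its AC and singular subspaces. Put
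\[
\mu(B)=\E\,\|E_B\one_o\|_\HS^2,\qquad \mu_\sg(B)=\E\,\|E_BP_\sg\one_o\|_\HS^2 .
\]
Then $\mu$ is the density of states, and $\mu_\sg(I)=0$ exactly when the spectrum in $I$ is a.s.\ purely AC. Note that $\mu_\sg$ is the mean of the singular part, which may exceed the singular part of $\mu$.

\subsection{Presentation of our results}
Let $(\psi_j)$ be any orthonormal basis of eigenfunctions of $H_N=H_{\bG_N}$, with eigenvalues $\lambda_j$. We begin with multiplication operators. As in \cite{AS,AISW}, let $\tilde g_N^z$ be the Green's function of the universal cover of $\bG_N$, and set
\[
[f]_z=\frac{\int_{\bG_N}f(t)\Im\tilde g^z_N(\tilde t,\tilde t)\,\dd t}{\int_{\bG_N}\Im\tilde g^z_N(\tilde t,\tilde t)\,\dd t}\qquad(\Im z>0),
\]
where $\tilde t$ is a lift of $t$.

\begin{thm}\label{thm:qe}
Assume \textbf{\emph{(BST)}} and \textbf{\emph{(WEXP)}}. Let $I$ be a compact interval in which $H_\bT$ a.s.\ has purely AC spectrum. Then for all functions $f_N$ on $\bG_N$ with $\|f_N\|_\infty\le1$,
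\[
\lim_{\eta\downarrow0}\limsup_{N\to\infty}\frac1N\sum_{\lambda_j\in I}\big|\langle\psi_j,f_N\psi_j\rangle-[f_N]_{\lambda_j+\ii\eta}\big|^2=0 .
\]
\end{thm}

If $\mu(I)>0$, the number $N(I)$ of eigenvalues in $I$ is asymptotic to $\mu(I)N$, so one may divide by $N(I)$ instead of $N$.

We now allow general observables, off-diagonal matrix elements and singular spectrum. For $K\in\mathscr K_r(\bG_N)$ put $K_{jk}=\langle\psi_j,K\psi_k\rangle$ and
\[
\langle K\rangle_z=\frac{\Tr\big(K\Im(H_N-z)^{-1}\big)}{\Tr\Im(H_N-z)^{-1}} .
\]
For fixed $z$ this is a local average, and $\langle f_N\rangle_z-[f_N]_z\to0$ (Lemma~\ref{lem:conv}). Let $I\subset\R$ be a compact set and $I^\eta$ its closed $\eta$-neighbourhood. For $\tau\in\R$ define
\[
\Var^I_{N,\eta}(K,\tau)=\frac1N\sum_{\substack{\lambda_j,\lambda_k\in I^\eta\\ |\lambda_j-\lambda_k-\tau|\le\eta}}\big|K_{jk}-\delta_{jk}\langle K\rangle_{\lambda_k+\ii\eta}\big|^2 ,
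\]
\[
\cV_r(I)=\limsup_{\eta\downarrow0}\,\limsup_{N\to\infty}\ \sup_{K\in\mathscr K_r(\bG_N),\ \tau\in\R}\Var^I_{N,\eta}(K,\tau).
\]

\begin{thm}\label{thm:main}
Assume \textbf{\emph{(BST)}} and \textbf{\emph{(WEXP)}}. For every compact set $I\subset\R$ and every $r\ge0$,
\[
\cV_r(I)\le152\,\mu_\sg(I).
\]
In particular, $\cV_r(I)=0$ if the spectrum of $H_\bT$ in $I$ is a.s.\ purely AC.
\end{thm}

The terms with $j=k$ and $\tau=0$ give quantum ergodicity, and the others give weak mixing. For the converse, recall that $\Pb$ is \emph{ergodic} if every event which does not depend on the root has probability $0$ or $1$.

\begin{thm}\label{thm:converse}
Assume \textbf{\emph{(BST)}} and let $I$ be compact. Then $\cV_0(I)>0$ in each of the following cases:
\begin{enumerate}[\rm(i)]
\item with positive probability, $H_\bT$ has an eigenvalue in $I$;
\item $\Pb$ is ergodic, $\mu(I)>0$, and \textbf{\emph{(WEXP)}} fails.
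\end{enumerate}
\end{thm}

\subsection{Consequences}
Suppose that \textbf{(BST)} holds, $\Pb$ is ergodic, $\mu(I)>0$, and there is a.s.\ no singular continuous spectrum in $I$. By Theorems~\ref{thm:main} and~\ref{thm:converse}, $\cV_r(I)=0$ \emph{if and only if} \textbf{(WEXP)} holds and the spectrum in $I$ is a.s.\ purely AC.

In the equilateral setting of \cite{ISW}, $[f]_{\lambda+\ii\eta}$ converges as $\eta\downarrow0$ to the explicit average found there, uniformly on compact subsets of the open bands. So Theorem~\ref{thm:qe} contains \cite[Theorem 2.2]{ISW}, as well as \cite[Theorem 2.1]{AISW} and \cite[Theorem 1.1]{AS}.

Without \textbf{(Green)} there is no uniform lower bound on $\Im\tilde g_N^z$. The eigenfunctions nevertheless charge every macroscopic set.

\begin{cor}\label{cor:mass}
Under the assumptions of Theorem~\ref{thm:qe}, let $X_N\subset V_N$ satisfy $\liminf|X_N|/N>0$, and let $\eps_N\to0$. Then only $o(N)$ of the $\lambda_j\in I$ satisfy $\sum_{x\in X_N}\|\one_x\psi_j\|^2\le\eps_N$.
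\end{cor}

Next we consider Anderson models. Let $G_N$ be $(q+1)$-regular graphs, $q\ge2$, with few short cycles and satisfying \textbf{(WEXP)}. In model \textbf{(C)}, take the $U(x)$ i.i.d.\ with an absolutely continuous law. In model \textbf{(Q)}, give all edges the same length and the same symmetric potential, and take the $\alpha_x$ i.i.d.\ with a bounded, absolutely continuous law. Then \textbf{(BST)} holds a.s., by the law of large numbers. Let $\Sigma$ be the set of $\lambda$ at which $G_\bT^{\lambda+\ii0}(o,o)$ a.s.\ exists, is finite and has positive imaginary part. In model \textbf{(Q)}, remove from $\Sigma$ the Dirichlet eigenvalues of an edge.

\begin{cor}\label{cor:anderson}
In these models, at any disorder, $\Sigma$ a.s.\ carries the whole AC spectrum of $H_\bT$. Almost surely, $\cV_r(I)=0$ for all $r$ and all compact $I\subset\Sigma$.
\end{cor}

Quantum ergodicity for these models was proved at weak disorder, inside the unperturbed bands \cite{AS3,AISW}. Corollary~\ref{cor:anderson} also covers the resonant regime of Aizenman and Warzel \cite{AW}, and extends up to any mobility edge. For a different notion of delocalization up to the mobility edge, at large degree, see \cite{LL}.

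\begin{rem}
Theorem~\ref{thm:main} applies to the giant component of the Erd\H{o}s--R\'enyi graph $G(n,d/n)$ with $d>1$ fixed. This component converges to the Poisson Galton--Watson tree conditioned to survive, and it satisfies \textbf{(WEXP)} by \cite{LM}. These statements hold in probability, hence a.s.\ along subsequences. By \cite[Theorem 1]{AB}, $\mu_\sg(\R)\to0$ as $d\to\infty$. So for large fixed $d$ the quantum variance is small on every compact set, although the tree has a dense set of eigenvalues.
\end{rem}

\begin{rem}
We obtain no rate of convergence, and we do not decide whether $\cV_r(I)$ can vanish in the presence of singular continuous spectrum. Some restriction on the vertex conditions is unavoidable. Self-adjoint conditions can decouple a $4$-regular Schreier graph into its monochromatic cycles. The limit then has purely AC spectrum, but there is an eigenbasis in which each function lives on one colour.
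\end{rem}

\section{Relationship between the continuous and discrete problems}\label{sec:relations}

In this section $\bT$ is a fixed tree on which $H$ is self-adjoint. The \emph{half-tree} $T_b$ is the component of $t_b$ once the edge $b$ is removed. We write $e\succeq b$ if some non-backtracking path has first edge $b$ and last edge $e$. If this path has $n+1$ edges, $e$ is in \emph{generation $n$} of $b$. The relation $e\succeq\hat b$ is symmetric in $b$ and $e$, and means that these edges point away from each other. Scalar products are linear on the right.

\subsection{The Green's function at the vertices}
In model \textbf{(Q)}, let $C_b(z)$ and $S_b(z)$ be the values at $t_b$ of the solutions of $-\psi''+U\psi=z\psi$ with Cauchy data $(1,0)$ and $(0,1)$ at $o_b$. Constancy of the Wronskian gives $S_b=S_{\hat b}$. Any solution on $b$ satisfies $S_b\psi_b'(0)=\psi(t_b)-C_b\psi(o_b)$. Put
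\[
a_b=\frac1{S_b},\quad v_x=\alpha_x+\sum_{o_b=x}\frac{C_b}{S_b}\quad\text{in \textbf{(Q)}},\qquad\qquad a_b=-1,\quad v_x=U(x)-z\quad\text{in \textbf{(C)}}.
\]
These functions are meromorphic in $z$ and real on $\R$, and $a_b$ has no zeros. In model \textbf{(Q)}, if $b$ has length $L_b$, comparison with a constant potential gives
\begin{equation}\label{e:sturm}
0<a_b\le\frac{k}{\sinh kL_b},\qquad \frac{C_b}{S_b}\ge k\qquad\text{at }z=-k^2-D,\ k>0 .
\end{equation}
So in both models, $v_x\to+\infty$ and $a_b$ stays bounded as $z\to-\infty$. Let $\Lambda$ be the symmetric matrix with $\Lambda(x,x)=v_x$, $\Lambda(o_b,t_b)=-a_b$, and all other entries zero. For finite $\Omega\subset V$, its restriction $\Lambda_\Omega$ satisfies
\begin{equation}\label{e:det}
\det\Lambda_\Omega\sim\prod_{x\in\Omega}v_x\qquad(z\to-\infty).
\end{equation}

For $\Im z>0$ the Green's function $G^z$ is symmetric, and the vertex conditions read
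\begin{equation}\label{e:vertex}
v_xG^z(x,w)-\sum_{o_b=x}a_bG^z(t_b,w)=\delta_{xw}\qquad(x,w\in V).
\end{equation}
We also have the usual multiplicative property
\begin{equation}\label{e:mult}
G^z(t_b,w)=\zeta_b\,G^z(o_b,w)\quad\text{for }w\notin T_b,\qquad \zeta_b:=\frac{G^z(o_b,t_b)}{G^z(o_b,o_b)} .
\end{equation}
Indeed, on $b\cup T_b$ the function $G^z(o_b,o_b)G^z(\cdot,w)-G^z(o_b,w)G^z(\cdot,o_b)$ is an $L^2$ solution vanishing at $o_b$. It is zero because the Dirichlet problem there is self-adjoint.

In model \textbf{(Q)}, fix $z_0=z_0(D)$ below the spectrum, and put $\xi_x=G^{z_0}(\cdot,x)\in L^2$ and $\varkappa(\lambda)=\pi^{-1/2}|\lambda-z_0|^{-1}$. In model \textbf{(C)}, put $\xi_x=\delta_x$ and $\varkappa=\pi^{-1/2}$.

\begin{lem}\label{lem:spectral}
\begin{enumerate}[\rm(i)]
\item For almost every (a.e.) $\lambda$, the limits $g(x,y)=G^{\lambda+\ii0}(x,y)$ are finite, $g(x,x)\neq0$, the matrix $\Im g$ is positive semidefinite, and
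\[
\frac{\dd}{\dd\lambda}\langle\xi_x,E_{(-\infty,\lambda]}\xi_y\rangle=\varkappa(\lambda)^2\,\Im g(x,y).
\]
\item Let $u$ be orthogonal to all $E_B\xi_x$. Then $u=0$ in model \textbf{\emph{(C)}}. In model \textbf{\emph{(Q)}}, its spectral measure is carried by the Dirichlet eigenvalues of the edges. Hence the vectors $P_\ac E_B\xi_x$ span a dense subspace of the AC subspace.
\end{enumerate}
\end{lem}

\begin{proof}
By the resolvent identity, $\Im G^z(x,y)$ is the Poisson integral of the measure $\varkappa(t)^{-2}\langle\xi_x,E_{\dd t}\xi_y\rangle$. Thus $G^z(x,x)$ is a non-zero Herglotz function, and $G^z(x,y)$ is a difference of Herglotz functions. Part (i) follows from the standard theory of their boundary values.

Part (ii) is clear in model \textbf{(C)}. In model \textbf{(Q)}, for non-real $z$,
\[
\big((H-z)^{-1}u\big)(x)=\langle\xi_x,(H-z_0)(H-z)^{-1}u\rangle=0\qquad(x\in V).
\]
So $(H-z)^{-1}u=(H_{\rm D}-z)^{-1}u$, where $H_{\rm D}$ is the direct sum of the Dirichlet operators of the edges. Hence $u$ has the same spectral measure for $H$ and $H_{\rm D}$.
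\end{proof}

Call $\lambda$ \emph{good} if the conclusions of Lemma~\ref{lem:spectral}(i) hold, and $\lambda$ is neither a pole of any $v_x$ or $a_b$ nor a zero of any $\det\Lambda_\Omega$. By \eqref{e:det}, a.e.\ $\lambda$ is good. At a good energy \eqref{e:vertex} and \eqref{e:mult} hold for $g$. Applied to $g(\cdot,o_b)$ at $t_b$, and to $g(\cdot,x)$ at $x$, they give
\begin{equation}\label{e:rec}
\zeta_b\Big(v_{t_b}-\sum_{e\in\cN_b^+}a_e\zeta_e\Big)=a_b,\qquad g(x,x)\Big(v_x-\sum_{o_b=x}a_b\zeta_b\Big)=1 .
\end{equation}
In particular $\zeta_b\neq0$.

\subsection{Non-backtracking eigenfunctions}
Fix a good $\lambda$. Let $\cH_\lambda$ be the complex Hilbert space generated by vectors $\phi_x$, $x\in V$, with $\langle\phi_x,\phi_y\rangle=\Im g(x,y)$. The imaginary part of \eqref{e:vertex} gives
\begin{equation}\label{e:eigen}
v_x\phi_x=\sum_{o_b=x}a_b\phi_{t_b}.
\end{equation}
Following \cite{A,AS,ISW}, we set
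\[
h_b=a_b(\phi_{t_b}-\zeta_b\phi_{o_b}).
\]

\begin{lem}\label{lem:h}
We have $h_b\perp h_e$ whenever $e\succeq\hat b$. For all $x$, $b$ and $n\ge0$,
\begin{equation}\label{e:expand}
\phi_x=g(x,x)\sum_{o_b=x}h_b,\qquad h_b=\sum_{e\text{ in generation }n\text{ of }b}\frac{g(o_b,o_e)}{g(o_b,o_b)}\,h_e .
\end{equation}
Moreover,
\begin{equation}\label{e:one}
|g(x,x)|\sum_{o_b=x}\|h_b\|^2\le1 .
\end{equation}
\end{lem}

\begin{proof}
The first identity in \eqref{e:expand} follows from \eqref{e:eigen} and \eqref{e:rec}. So does
\[
\sum_{e\in\cN_b^+}h_e=\Big(v_{t_b}-\sum_{e\in\cN_b^+}a_e\zeta_e\Big)\phi_{t_b}-a_b\phi_{o_b}=\frac{h_b}{\zeta_b}.
\]
Iterating this and using \eqref{e:mult} gives the second identity.

If $w\notin T_b$, then \eqref{e:mult} gives
\[
\langle\phi_w,h_b\rangle=a_b\big[\Im(\zeta_b\,g(o_b,w))-\zeta_b\Im g(o_b,w)\big]=a_b\Im\zeta_b\;\overline{g(o_b,w)} .
\]
Let $e\succeq\hat b$ with $e\neq\hat b$. Then $o_e,t_e\notin T_b$ and $o_b\notin T_e$, so
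\[
\langle h_e,h_b\rangle=a_ea_b\Im\zeta_b\;\overline{\big(g(o_b,t_e)-\zeta_e\,g(o_b,o_e)\big)}=0 .
\]
The case $e=\hat b$ follows by expanding $h_{\hat b}$ over its successors. Finally, $|g(x,x)|^2\sum_{o_b=x}\|h_b\|^2=\|\phi_x\|^2=\Im g(x,x)$, which gives \eqref{e:one}.
\end{proof}

Let $P_b$ be the orthogonal projection onto $\C h_b$, which is zero if $h_b=0$. By Lemma~\ref{lem:h},
\[
Q_b=\sum_{e\in\cN_b^+}P_e\qquad\text{and}\qquad D_b=Q_b-P_b
\]
are orthogonal projections. Distinct edges in one generation of $b$ point away from each other. Hence the sum of the $P_e$ over generation $n$ is a projection, and it equals $P_b$ plus the sum of the $D_e$ over generations $0,\dots,n-1$. Letting $n\to\infty$, and doing the same for $\hat b$, we get an orthogonal decomposition
\begin{equation}\label{e:decomp}
1=P_b+P_{\hat b}+\sum_{e\succeq b}D_e+\sum_{e\succeq\hat b}D_e .
\end{equation}
To see that the sum is the identity, note that by \eqref{e:expand} the range of $P_b+P_{\hat b}$ is
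\[
W_b:=\operatorname{span}(h_b,h_{\hat b})=\operatorname{span}(\phi_{o_b},\phi_{t_b})=\operatorname{span}(\phi_{o_b},h_b).
\]
Every other $\phi_w$ is then reached through $\phi_{t_e}=h_e/a_e+\zeta_e\phi_{o_e}$.

\section{Proof of the main theorem}\label{sec:proof}

In \S\ref{sec:limit} we pass to the limit together with the observable. The variance then becomes the norm of an operator which commutes with $H$ up to the energy shift $\tau$. Such an operator decomposes into maps $\cH_\lambda\to\cH_{\lambda+\tau}$. After describing the branch vertices of the tree in \S\ref{sec:branch}, we show in \S\ref{sec:rigid} that these maps are scalar if $\tau=0$ and zero otherwise. This is the heart of the proof. We return to the finite graphs in \S\ref{sec:end}.

\subsection{Passing to the limit}\label{sec:limit}
Assume \textbf{(BST)} and let $K_N\in\mathscr K_r(\bG_N)$. We regard the blocks $\one_xK_N\one_y$ as marks. In the definition of local convergence we now also ask that they converge in the weak operator topology, after unitary rescaling of the edges. The marks lie in compact sets. So every subsequence has a further subsequence along which $(\bG_N,K_N)$, rooted uniformly, converges in law to some $(\bT,K,o)$ with $K\in\mathscr K_r(\bT)$. We call this a \emph{marked limit}.

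An object is \emph{equivariant} if it is a measurable function of the marked tree, is compatible with isomorphisms, and does not involve the root. Like any local limit, a marked limit obeys the mass transport principle \cite{BS,AL}:
\[
\E\sum_x m(o,x)=\E\sum_x m(x,o)\qquad\text{for equivariant }m\ge0 .
\]
In particular, a property which a.s.\ holds at the root a.s.\ holds at every vertex. The tree is infinite, because the $G_N$ are connected.

\begin{lem}\label{lem:erg}
Under \textbf{\emph{(WEXP)}}, every marked limit is ergodic and $2<\E\deg(o)<\infty$.
\end{lem}

\begin{proof}
Suppose an invariant event $\mathcal A$ has probability $p\in(0,1)$. Choose a continuous function $\Theta$ of the rooted marked graph, with values in $[0,1]$, such that $\E[\deg(o)|\Theta-1_{\mathcal A}|]<\eps$. By mass transport, $\E\sum_{x\sim o}|\Theta(o)-\Theta(x)|<2\eps$. Evaluate $\Theta$ at the vertices of $\bG_N$. By uniform integrability, the sum of $|\Theta(x)-\Theta(y)|$ over the edges is at most $\eps N$ for large $N$. By the coarea formula, some set $\{\Theta>t\}$ with $\frac13\le t\le\frac23$ has at most $3\eps N$ boundary edges. Its size lies between $(p-4\eps)N$ and $(p+4\eps)N$. For small $\eps$ this contradicts \textbf{(WEXP)}.

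The mean degree of $G_N$ tends to $\E\deg(o)<\infty$. If this limit is at most $2$, a spanning tree of $G_N$ contains all but $o(N)$ edges. Remove a vertex which splits the spanning tree into parts of size at most $N/2$. Its degree is $o(N)$, by uniform integrability. Some union of the parts has size between $N/4$ and $3N/4$, and has $o(N)$ boundary edges in $G_N$. This again contradicts \textbf{(WEXP)}.
\end{proof}

For an equivariant, uniformly bounded operator $A$ on $L^2(\bT)$, put $\|A\|_2^2=\E\|A\one_o\|_\HS^2$. Mass transport gives $\|A\|_2=\|A^*\|_2$. So multiplying on either side by an equivariant contraction does not increase $\|\cdot\|_2$. Let $\mathscr H$ be the Hilbert space completion of the operators with $\|A\|_2<\infty$. The contractions form a closed convex subset of $\mathscr H$, since the blocks of a Cauchy sequence converge a.s.\ along a subsequence.

Left and right multiplication by $E_B$ are commuting projection-valued measures on $\mathscr H$. They combine into one on $\R^2$. Let $A_\tau$ be the component of $A\in\mathscr H$ on the line $\Delta_\tau=\{(\lambda',\lambda):\lambda'-\lambda=\tau\}$. By the mean ergodic theorem,
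\[
A_\tau=\lim_{T\to\infty}\frac1T\int_0^Te^{-\ii t\tau}e^{\ii tH}Ae^{-\ii tH}\,\dd t\quad\text{in }\mathscr H .
\]
If $A$ is a contraction, then so is $A_\tau$. Almost surely, $e^{\ii tH}A_\tau=A_\tau e^{\ii t(H+\tau)}$ for all rational $t$, hence for all $t$. Therefore
\begin{equation}\label{e:inter}
A_\tau E_B=E_{B+\tau}A_\tau\quad\text{for all Borel }B.
\end{equation}

For a bounded continuous function $F$, define measures on $\R^2$ by
\[
\nu_N^F=\frac1N\sum_{j,k}|(K_N)_{jk}-\delta_{jk}F(\lambda_k)|^2\,\delta_{(\lambda_j,\lambda_k)},\qquad \nu^F(B'\times B)=\|E_{B'}(K-F(H))E_B\|_2^2 .
\]
If $I$ is compact and $A=E_IKE_I$, then
\begin{equation}\label{e:lines}
\nu^F(\Delta_0\cap I^2)=\|A_0-F(H)E_I\|_2^2,\qquad \nu^F(\Delta_\tau\cap I^2)=\|A_\tau\|_2^2\quad(\tau\neq0).
\end{equation}
The next lemma is proved in Appendix~\ref{app}.

\begin{lem}\label{lem:conv}
Along a subsequence with a marked limit, the following hold.
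\begin{enumerate}[\rm(i)]
\item We have $\sum_j(1+\lambda_j^2)^{-1}\le CN$, and $\frac1N\sum_j\delta_{\lambda_j}\to\mu$ vaguely.
\item We have $\nu_N^F\to\nu^F$ vaguely.
\item For fixed $\eta>0$, $\langle K_N\rangle_{\lambda+\ii\eta}$ converges locally uniformly in $\lambda$ to a continuous function. If $K_N=f_N$, then $[f_N]_{\lambda+\ii\eta}$ converges locally uniformly to the same function.
\end{enumerate}
\end{lem}

\subsection{Branch vertices}\label{sec:branch}
For the rest of this section we assume \textbf{(WEXP)}. Call $b$ \emph{infinite} if $T_b$ is infinite. Let $\cS$ be the set of \emph{branch vertices}, those which are the origin of at least three infinite edges. The following degree count is of a familiar kind; compare \cite[\S6]{AL}.

\begin{lem}\label{lem:branch}
Let $\cO$ be an a.s.\ non-empty equivariant set of directed edges, such that $b\in\cO$ if and only if $b$ has a successor in $\cO$. Then a.s.\ $\cO$ is the set of infinite edges. Moreover, a.s.\ $\cS\neq\emptyset$, and each component of $V\setminus\cS$ is finite and has at most two neighbours in $\cS$.
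\end{lem}

\begin{proof}
Each edge of $\cO$ starts a ray in $\cO$, so it is infinite. Every edge directed towards the end of such a ray is in $\cO$. Hence each edge has at least one orientation in $\cO$, and the number $n(x)$ of edges of $\cO$ leaving $x$ is at least $1$.

For $b\in\cO$, we have $\hat b\notin\cO$ exactly when $n(o_b)=1$. By mass transport, the expected number of edges leaving $o$ which are not in $\cO$ is therefore $\Pb(n(o)=1)$. Thus
\[
\E\deg(o)=\E\,n(o)+\Pb(n(o)=1)=\E\max(n(o),2).
\]
By Lemma~\ref{lem:erg}, the set $\cS'=\{x:n(x)\ge3\}$ is a.s.\ non-empty.

If $T_b$ meets $\cS'$, then $b\in\cO$. So a component of $V\setminus\cS'$ has at most two neighbours in $\cS'$: the median of three neighbours would lie both in the component and in $\cS'$. Let each vertex of a component send unit mass to each neighbour of that component. No vertex sends more than $2$, so a.s.\ no vertex receives infinite mass. Hence all components are finite. It follows that every infinite $T_b$ meets $\cS'$, so $b\in\cO$. Thus $\cO$ is the set of infinite edges and $\cS'=\cS$.
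\end{proof}

The set of infinite edges itself satisfies the hypothesis, so the statements about $\cS$ always hold. For $x\in\cS$, let $\Omega_x$ be the component of $x$ in $(V\setminus\cS)\cup\{x\}$. It is finite. Its outer boundary $\partial\Omega_x\subset\cS$ has exactly one vertex in $T_b$ for each infinite $b$ leaving $x$, and no other vertices. The relation $y\in\partial\Omega_x$ is symmetric and makes $\cS$ a connected graph.

At a good energy, we can solve \eqref{e:eigen} on $\Omega_x$ in terms of the boundary values. Write $[x,y]$ for the path from $x$ to $y$. Cramer's rule on a tree gives
\begin{equation}\label{e:dirichlet}
\phi_x=\sum_{y\in\partial\Omega_x}u_{xy}(\lambda)\phi_y,\qquad u_{xy}=\frac{\det\Lambda_{\Omega_x\setminus[x,y]}}{\det\Lambda_{\Omega_x}}\prod_{b\text{ along }[x,y]}a_b .
\end{equation}
The function $u_{xy}$ is meromorphic and non-zero at good energies. By \eqref{e:det} it tends to $0$ as $z\to-\infty$. Hence $\rho_{xy}=u_{xy}u_{yx}$ has no real period, and for each $\tau\neq0$,
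\begin{equation}\label{e:aperiodic}
\rho_{xy}(\lambda+\tau)\neq\rho_{xy}(\lambda)\quad\text{for all but countably many }\lambda .
\end{equation}

\subsection{Rigidity at a fixed energy}\label{sec:rigid}
Suppose that $\lambda$ is a.s.\ good. By ergodicity, $\cH_\lambda$ is either a.s.\ zero or a.s.\ non-zero. In the second case Lemma~\ref{lem:h} shows that $\{b:h_b\neq0\}$ satisfies the hypothesis of Lemma~\ref{lem:branch}. So a.s.
\begin{equation}\label{e:open}
h_b\neq0\iff b\text{ is infinite},\qquad\text{and}\qquad\phi_x\neq0\ \text{ for all }x .
\end{equation}

\begin{prp}\label{prp:rigid}
Fix $\tau\in\R$. For a.e.\ $\lambda$, every equivariant contraction $A:\cH_\lambda\to\cH_{\lambda+\tau}$ is a.s.\ zero if $\tau\neq0$, and is a.s.\ a deterministic scalar if $\tau=0$.
\end{prp}

\begin{proof}
Primes denote objects at energy $\lambda'=\lambda+\tau$. By Fubini's theorem we may assume that a.s.\ $\lambda$ and $\lambda'$ are good, and that for $\tau\ne0$ the inequality \eqref{e:aperiodic} holds for all $x\in\cS$ and $y\in\partial\Omega_x$. We may also assume that both spaces are non-zero, so that \eqref{e:open} holds at both energies.

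\smallskip
\emph{Step 1: almost surely,}
\begin{equation}\label{e:step1}
D'_eAh_b=0\quad\text{whenever }e\succeq\hat b .
\end{equation}
For $n\ge1$, let $\sum_n$ denote the sum over non-backtracking paths $(b_1,\dots,b_n)$ starting at $o$. Put
\[
s_n=\E\sum\nolimits_n\|P'_{\hat b_1}AP_{b_n}\|_\HS^2 .
\]
For fixed $b_1$ the projections $P_{b_n}$ are mutually orthogonal, and $P'_{\hat b_1}$ has rank at most one. Hence $s_n\le\E\deg(o)$.

A path can be extended at either end, and mass transport lets us place the root at any of its vertices. Therefore
\[
s_{n+1}=\E\sum\nolimits_n\|P'_{\hat b_1}AQ_{b_n}\|_\HS^2=\E\sum\nolimits_n\|Q'_{\hat b_1}AP_{b_n}\|_\HS^2,\qquad s_{n+2}=\E\sum\nolimits_n\|Q'_{\hat b_1}AQ_{b_n}\|_\HS^2 .
\]
Since $Q_b=P_b+D_b$ is an orthogonal sum, we get
\[
s_{n+1}-s_n=\E\sum\nolimits_n\|D'_{\hat b_1}AP_{b_n}\|_\HS^2,\qquad s_{n+2}-2s_{n+1}+s_n=\E\sum\nolimits_n\|D'_{\hat b_1}AD_{b_n}\|_\HS^2 .
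\]
So $(s_n)$ is non-decreasing, convex and bounded, hence constant. Thus $D'_{\hat b_1}AP_{b_n}=0$ for every path, which is \eqref{e:step1}.

\smallskip
\emph{Step 2: almost surely, $AW_b\subset W'_b$ whenever $b$ and $\hat b$ are both infinite.}
Let $e\succeq b$, and expand $h_b$ by \eqref{e:expand} over the generation containing $e$. All other edges of this generation point away from $e$, so \eqref{e:step1} gives
\begin{equation}\label{e:propagate}
D'_eAh_b=\frac{g(o_b,o_e)}{g(o_b,o_b)}\,D'_eAh_e .
\end{equation}
Write $\beta_e=\|D'_eAh_e\|^2$ and $x=o_b$. The $D'_e$ with $e\succeq b$ are mutually orthogonal, so Bessel's inequality gives
\[
\sum_{e\succeq b}|g(x,o_e)|^2\beta_e\le|g(x,x)|^2\|h_b\|^2 .
\]
Multiply by $\|h_{b_*}\|^2$, and sum over the ordered pairs $b_*\neq b$ of edges leaving $x$. By \eqref{e:one},
\begin{equation}\label{e:sent}
\sum_{b_*\neq b}\ \sum_{e\succeq b}\|h_{b_*}\|^2\,|g(x,o_e)|^2\,\beta_e\le1 .
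\end{equation}

Regard each term of \eqref{e:sent} as a mass sent from $x$ to $o_e$. For a given $e$, the edge $b_*$ runs through all generations $n\geq1$ of $\hat e$, and it determines $x$ and $b$. For such $b_*$ we have $g(t_e,o_{b_*})=\zeta_e\,g(o_e,o_{b_*})$. So \eqref{e:expand}, applied to $h_{\hat e}$, gives
\[
\sum_{b_*\text{ in generation }n\text{ of }\hat e}\|h_{b_*}\|^2\,|g(o_{b_*},o_e)|^2=\Big|\frac{g(t_e,t_e)}{\zeta_e}\Big|^2\|h_{\hat e}\|^2 .
\]
The right side does not depend on $n$. The vertex $o_e$ therefore receives infinite mass unless $\beta_e\|h_{\hat e}\|=0$. By \eqref{e:sent} and mass transport, a.s.\ $\beta_e=0$ whenever $\hat e$ is infinite.

Now let $\hat b$ be infinite. Then $\hat e$ is infinite for all $e\succeq b$, so $D'_eAh_b=0$ for these $e$ by \eqref{e:propagate}. The same holds for $e\succeq\hat b$ by \eqref{e:step1}. By \eqref{e:decomp}, $Ah_b\in W'_b$. Exchanging $b$ and $\hat b$ completes the step.

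\smallskip
\emph{Step 3: $A$ is diagonal at the branch vertices.}
Let $x\in\cS$, and let $b_1\neq b_2$ be infinite edges leaving $x$. Their reversals are infinite too. By Step 2,
\[
A\phi_x\in W'_{b_1}\cap W'_{b_2}=\operatorname{span}(\phi'_x,h'_{b_1})\cap\operatorname{span}(\phi'_x,h'_{b_2}).
\]
By \eqref{e:expand} and \eqref{e:open}, $\phi'_x$ is a non-zero multiple of a sum of at least three non-zero orthogonal vectors $h'_b$. So $\phi'_x,h'_{b_1},h'_{b_2}$ are linearly independent. Hence $A\phi_x=c_x\phi'_x$ for some $c_x\in\C$.

\smallskip
\emph{Step 4: conclusion.}
The vectors $\phi'_y$, $y\in\partial\Omega_x$, are linearly independent. Indeed, solving \eqref{e:eigen} on $\Omega_x$ shows that their span contains $\phi'_w$ for all $w\in\Omega_x$. It therefore contains the $h'_b$ with $o_b=x$, among which are $|\partial\Omega_x|$ non-zero orthogonal vectors.

Applying $A$ to \eqref{e:dirichlet} and comparing coefficients, we find
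\begin{equation}\label{e:cxy}
c_x\,u_{xy}(\lambda')=c_y\,u_{xy}(\lambda)\qquad(x\in\cS,\ y\in\partial\Omega_x).
\end{equation}
If $\tau=0$, then $c_x=c_y$. So $c_x$ is constant on $\cS$, and it is deterministic by ergodicity. If $\tau\neq0$, multiply \eqref{e:cxy} by the same relation with $x$ and $y$ exchanged. This gives $c_xc_y\,(\rho_{xy}(\lambda')-\rho_{xy}(\lambda))=0$. So one of $c_x,c_y$ vanishes, and by \eqref{e:cxy} both do.

Finally, every vertex lies in some $\Omega_x$, so the $\phi_x$ with $x\in\cS$ span a dense subspace of $\cH_\lambda$. The proposition follows.
\end{proof}

We now integrate over the energy.

\begin{prp}\label{prp:commutant}
Let $A$ be an equivariant contraction on $L^2(\bT)$ such that a.s.\ $AE_B=E_{B+\tau}A$ for all $B$. If $\tau\neq0$, then $AP_\ac=0$ a.s. If $\tau=0$, then $AP_\ac=c(H)P_\ac$ a.s., for a deterministic Borel function $c$ with $|c|\le1$.
\end{prp}

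\begin{proof}
For finite linear combinations $\xi,\xi'$ of the $\xi_x$, we have
\[
|\langle\xi',AE_B\xi\rangle|=|\langle E_{B+\tau}\xi',AE_B\xi\rangle|\le\|E_{B+\tau}\xi'\|\,\|E_B\xi\| .
\]
Take $B=(\lambda-\eps,\lambda+\eps]$, divide by $2\eps$, let $\eps\to0$ and use Lemma~\ref{lem:spectral}(i). This shows that for a.e.\ $\lambda$ the formula
\[
\varkappa(\lambda+\tau)\varkappa(\lambda)\,\langle\phi'_x,A^\lambda\phi_y\rangle=\frac{\dd}{\dd\lambda}\langle\xi_x,AE_{(-\infty,\lambda]}\xi_y\rangle
\]
defines a contraction $A^\lambda:\cH_\lambda\to\cH_{\lambda+\tau}$. It is equivariant, and its matrix elements are jointly measurable in $\lambda$ and the tree.

By Proposition~\ref{prp:rigid} and Fubini's theorem, a.s.\ $A^\lambda=c(\lambda)$ for a.e.\ $\lambda$. Here $c$ is deterministic, $|c|\le1$, and $c=0$ if $\tau\neq0$. The derivative above is the density of the measure $B\mapsto\langle\xi_x,AP_\ac E_B\xi_y\rangle$. So $M=(A-c(H))P_\ac$ satisfies $\langle\xi_x,ME_B\xi_y\rangle=0$ for all $x$, $y$ and $B$. Since $E_{B+\tau}M=ME_B$, we get $\langle E_{B'}\xi_x,ME_B\xi_y\rangle=0$ for all $B'$ as well, and $M=P_\ac MP_\ac$. By Lemma~\ref{lem:spectral}(ii), $M=0$.
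\end{proof}

\subsection{End of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a subsequence of values of $N$, together with $\eta=\eta_N\to0$, $K_N$ and $\tau_N$, along which $\Var^I_{N,\eta}(K_N,\tau_N)\to\cV_r(I)$. We may assume that the $\tau_N$ are bounded, since otherwise the sums are empty. Extracting further, we may assume that $\tau_N$ converges and that there is a marked limit.

Let $A=E_IKE_I$. By \eqref{e:inter} and Proposition~\ref{prp:commutant},
\begin{equation}\label{e:singular}
\begin{aligned}
\|A_\tau\|_2^2&=\|A_\tau E_IP_\sg\|_2^2\le\mu_\sg(I)\qquad(\tau\neq0),\\
\|A_0-c(H)E_I\|_2^2&=\|(A_0-c(H))E_IP_\sg\|_2^2\le4\mu_\sg(I).
\end{aligned}
\end{equation}
Fix $\eps>0$. Choose a continuous, compactly supported $F$ with $|F|\le1$ which is close enough to $c$ in $L^2(I,\mu)$. Then \eqref{e:lines} gives
\[
\nu^F(\Delta_\tau\cap I^2)\le m:=4\mu_\sg(I)+\eps\qquad\text{for all }\tau .
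\]
The sets over which the variance is summed eventually lie in any given compact neighbourhood of $\Delta_{\lim\tau_N}\cap I^2$. So by Lemma~\ref{lem:conv}(ii), writing $K_{jk}=(K_N)_{jk}$,
\begin{equation}\label{e:withF}
\limsup_N\frac1N\sum_{\substack{\lambda_j,\lambda_k\in I^\eta\\|\lambda_j-\lambda_k-\tau_N|\le\eta}}|K_{jk}-\delta_{jk}F(\lambda_k)|^2\le m .
\end{equation}
In the same way,
\begin{equation}\label{e:diagF}
\lim_{\delta\downarrow0}\limsup_N\frac1N\sum_{\lambda_k\in I^{2\delta}}|K_{kk}-F(\lambda_k)|^2\le m .
\end{equation}

It remains to replace $F(\lambda_j)$ by $\langle K_N\rangle_{\lambda_j+\ii\eta}$. This average equals $\sum_kp_{jk}K_{kk}$, where
\[
p_{jk}=\frac{\theta(\lambda_j-\lambda_k)}{Z_j},\qquad\theta(t)=\frac{\eta^2}{\eta^2+t^2},\qquad Z_j=\sum_l\theta(\lambda_j-\lambda_l).
\]
Let $J$ be an interval of length $\eta$. If $\lambda_j\in J$, then $Z_j\ge\frac12\#\{l:\lambda_l\in J\}$. Hence $\sum_{\lambda_j\in J}Z_j^{-1}\le2$. Cutting $\R$ into such intervals, we obtain
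\[
\sum_jp_{jk}\le4\sum_{n\ge0}\frac1{1+n^2}<9,\qquad\sum_{\lambda_j\in I^\eta}\ \sum_{k:\,|\lambda_k-\lambda_j|>\delta}p_{jk}\le\frac{C}{\eta}\cdot C_\delta\,\eta^2N .
\]
The second bound uses Lemma~\ref{lem:conv}(i). Let $\omega$ be the modulus of continuity of $F$. By Jensen's inequality, for $\eta\le\delta$,
\begin{align*}
\frac1N\sum_{\lambda_j\in I^\eta}|\langle K_N\rangle_{\lambda_j+\ii\eta}-F(\lambda_j)|^2&\le\frac1N\sum_{\lambda_j\in I^\eta}\sum_kp_{jk}|K_{kk}-F(\lambda_j)|^2\\
&\le\frac{18}N\sum_{\lambda_k\in I^{2\delta}}|K_{kk}-F(\lambda_k)|^2+C\omega(\delta)^2+C'_\delta\,\eta .
\end{align*}
Let $N\to\infty$ and then $\delta\to0$. By \eqref{e:diagF}, the left side has upper limit at most $18m$. Together with \eqref{e:withF}, this gives $\cV_r(I)\le2m+36m=152\,\mu_\sg(I)+38\eps$. As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qe}]
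Every subsequence has a further subsequence with a marked limit. So for fixed $\eta$, Lemma~\ref{lem:conv}(iii) shows that $\langle f_N\rangle_{\lambda+\ii\eta}-[f_N]_{\lambda+\ii\eta}\to0$ uniformly on $I$. Now apply Theorem~\ref{thm:main}, keeping only the terms with $j=k$ and $\tau=0$.
\end{proof}

\section{The converse and the corollaries}\label{sec:converse}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Take any marked limit with $r=0$, and let $A=E_IKE_I$. Fix $\eta$, and let $F$ be the limit in Lemma~\ref{lem:conv}(iii). The set over which $\Var^I_{N,\eta}(K_N,0)$ is summed contains an open neighbourhood of $\Delta_0\cap I^2$. By Lemma~\ref{lem:conv}(ii) and \eqref{e:lines}, its lower limit is at least $\|A_0-F(H)E_I\|_2^2$. So it suffices to bound this quantity below, uniformly in $F$, for one marked limit.

(i) Take $K_N=\sum_x\sigma_x\one_x$ with independent uniform signs $\sigma_x$. By the law of large numbers, some realization has a marked limit in which the signs are uniform, independent, and independent of the tree. Since the signs are centred, $A$ is orthogonal to $F(H)E_I$ in $\mathscr H$, and hence so is $A_0$. Thus $\|A_0-F(H)E_I\|_2\ge\|A_0\|_2$. Averaging over the signs and using mass transport,
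\[
\|E_{B'}KE_B\|_2^2=\E\sum_x\|E_{B'}\one_xE_B\one_o\|_\HS^2=\E\|E_{B'}\one_oE_B\|_\HS^2
\]
for bounded $B,B'$. Consequently
\[
\|A_0\|_2^2\ge\E\sum_{\lambda\in I}\|E_{\{\lambda\}}\one_oE_{\{\lambda\}}\|_\HS^2 .
\]
This is positive, because with positive probability some eigenfunction $\psi$ with eigenvalue in $I$ has $\one_o\psi\ne0$.

(ii) Along a subsequence there are sets $X_N$ with $|X_N|/N\to p\in(0,1)$ and $o(N)$ boundary edges. Take $K_N=\sum_{x\in X_N}\one_x$. In a marked limit, $K=\chi\cdot1$, where $\chi\in\{0,1\}$ does not depend on the root and has mean $p$. Conditioned on $\chi$, the law of the unmarked tree obeys mass transport and is absolutely continuous with respect to $\Pb$. Ergodic laws are extremal \cite[\S4]{AL}, so this conditional law is $\Pb$. Hence
\[
\|A_0-F(H)E_I\|_2^2=\int_I\E|\chi-F(\lambda)|^2\,\dd\mu(\lambda)\ge p(1-p)\mu(I).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mass}]
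It is enough to work along a subsequence on which $K_N=\sum_{x\in X_N}\one_x$ has a marked limit $K=\sum_{x\in X}\one_x$. Then $\Pb(o\in X)>0$, and $A_0=c(H)E_I$ by \eqref{e:singular}. For Borel $B\subset I$,
\[
\int_Bc\,\dd\mu=\langle E_B,A\rangle_{\mathscr H}=\|KE_B\|_2^2=\|E_BK\|_2^2=\E\big[1_{\{o\in X\}}\|E_B\one_o\|_\HS^2\big].
\]
Suppose $\mu(B)>0$. By Lemma~\ref{lem:spectral}, $\cH_\lambda\neq0$ for $\lambda$ in a subset of $B$ of positive Lebesgue measure. By \eqref{e:open}, a.s.\ $E_B\xi_o\neq0$. So the range of $E_B$ contains a function, continuous in model \textbf{(Q)}, which does not vanish at $o$. Thus $E_B\one_o\neq0$ a.s., and $\int_Bc\,\dd\mu>0$. This shows that $c>0$ $\mu$-a.e.\ on $I$.

Let $F$ be bounded and continuous, let $\eps=\|F-c\|^2_{L^2(I,\mu)}$, and let $t>0$. For large $N$, if $(K_N)_{jj}\le\eps_N$, then either $|F(\lambda_j)|\le2t$ or $|(K_N)_{jj}-F(\lambda_j)|\ge t$. By Lemma~\ref{lem:conv} and \eqref{e:lines}, the number of such $\lambda_j\in I$, divided by $N$, has upper limit at most
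\[
\mu(I\cap\{|F|\le2t\})+\eps/t^2\le\mu(I\cap\{|c|\le3t\})+2\eps/t^2 .
\]
Let $\eps\to0$ and then $t\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:anderson}]
By \eqref{e:open}, $\cH_\lambda=0$ a.s.\ for a.e.\ $\lambda\notin\Sigma$. So $\Sigma$ carries the AC spectrum, by Lemma~\ref{lem:spectral}. By Theorem~\ref{thm:main}, it remains to see that $\mu_\sg(\Sigma)=0$. This is the classical spectral averaging argument \cite{SW,JL}, which we recall.

Let $t$ be the random parameter at $o$. Then $G^z(o,o)=(t+\Gamma(z))^{-1}$, where $\Gamma$ is independent of $t$. Let $m_t$ be the measure representing this Herglotz function. It is equivalent to the spectral measure of $\xi_o$, and $\int m_t(B)\,\dd t$ is the Lebesgue measure of $B$. Let $Z$ be the set of $\lambda\in\Sigma$ at which $\Gamma(\lambda+\ii0)$ is not a finite non-real number. By Fubini's theorem $Z$ is a.s.\ Lebesgue null. It does not depend on $t$, so $m_t(Z)=0$ a.s. On $\Sigma\setminus Z$ the boundary value of $G^z(o,o)$ is finite, so the singular part of $m_t$ gives this set no mass.

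Thus $E_\Sigma P_\sg\xi_x=0$ for all $x$. Lemma~\ref{lem:spectral}(ii) then gives $E_\Sigma P_\sg=0$.
\end{proof}

\appendix
\section{Continuity of the Green's function}\label{app}

We prove Lemma~\ref{lem:conv}. Consider deterministic rooted marked graphs $(\bG_n,K_n,o_n)$ converging to $(\bT,K,o)$, with all operators essentially self-adjoint in model \textbf{(C)}. Let $J_n:L^2(\bT)\to L^2(\bG_n)$ be the partial isometries which transport the cells of growing balls by the given isomorphisms, rescaling the edges. For uniformly bounded operators, say that $A_n\to A$ \emph{strongly} if $\|A_nJ_nu-J_nAu\|\to0$ for all $u$. Define Hilbert--Schmidt (HS) convergence in the same way. Strong convergence is stable under sums and products. A strongly convergent sequence times an HS convergent one is HS convergent.

\smallskip
\emph{Resolvents.} In model \textbf{(C)}, $H_nJ_nu-J_nHu\to0$ for $u$ in the core of finitely supported functions. So the resolvents converge strongly at non-real energies.

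In model \textbf{(Q)}, use \eqref{e:sturm} to choose $z_0$ so negative that $v_x\ge1+2\sum_{o_b=x}a_b$ for all graphs in the class. Then $\Lambda^{-1}$ is given by a Neumann series which converges in norm, uniformly in the graph, and whose $k$-th term has range $k$. Let $p_x$ be the function which solves the equation at energy $z_0$ on each edge, equals $1$ at $x$, and vanishes at the other vertices. Solving for the vertex values gives
\[
(H-z_0)^{-1}=(H_{\rm D}-z_0)^{-1}+\sum_{x,y}\Lambda^{-1}(x,y)\,\langle p_y,\cdot\rangle\,p_x .
\]
By the Volterra equation and the Arzel\`a--Ascoli theorem, solutions on an edge depend continuously, in $C^1$, on the length and on the potential in the weak-$*$ topology. Hence $(H_n-z_0)^{-1}\one_x$ is HS convergent, and its HS norm is bounded in terms of $D$.

\smallskip
\emph{Functions of $H$.} In both models, the Stone--Weierstrass theorem now shows that $\chi(H_n)\to\chi(H)$ strongly for continuous $\chi$ vanishing at infinity. Since the range of the resolvent is dense, this extends to bounded continuous $\chi$. If moreover $\lambda\chi(\lambda)$ is bounded, then $\chi(H_n)\one_x$ is HS convergent, with uniformly bounded HS norm. In model \textbf{(Q)} this follows by factoring out $(H_n-z_0)^{-1}$, and in model \textbf{(C)} it holds because $\one_x$ has rank one.

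For such $\chi$ we also have $\chi(H_n)K_n\to\chi(H)K$ strongly. Indeed, if $u$ is supported in one cell, then $K_nJ_nu$ is supported in finitely many cells and converges weakly, while each $\chi(H_n)\one_y$ converges in norm to a compact operator.

\smallskip
\emph{Conclusion.} Let $\chi_1,\chi_2$ be continuous and compactly supported, and let $\Im z>0$. By the above, the quantities
\[
\|\chi_1(H)\one_o\|_\HS^2,\qquad\|\chi_1(H)(K-F(H))\chi_2(H)\one_o\|_\HS^2,\qquad\big\langle(H-z)^{-1}\one_o,(H-z)^{-1}K\one_o\big\rangle_\HS
\]
are bounded functions of the rooted marked graph, and are continuous at almost every marked limit. For the third, note that $(H_n-z)^{-1}K_n\one_o$ converges strongly and has bounded HS norm. Their averages over the root of $\bG_N$ therefore converge to their expectations. These averages are
\[
\frac1N\sum_j|\chi_1(\lambda_j)|^2,\qquad\int|\chi_1|^2\otimes|\chi_2|^2\,\dd\nu_N^F,\qquad\frac{\Tr\big(K_N\Im(H_N-z)^{-1}\big)}{N\Im z}.
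\]
The first two, with the uniform bound on $\|(H-\ii)^{-1}\one_x\|_\HS$, prove (i) and (ii).

The third, taken for $K_N$ and for the identity, proves pointwise convergence in (iii), since the denominator has a positive limit. Numerator and denominator are equicontinuous in $\lambda$ by the resolvent identity, so the convergence is locally uniform. Finally, by \textbf{(BST)}, the universal cover of $\bG_N$, marked with the lift of $f_N$ and rooted above a uniform vertex, has the same limit as $(\bG_N,f_N)$. The same argument therefore applies to $[f_N]_z$ and gives the same limit. \qed

\end{document}
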